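\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\lag}{\mathfrak{l}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\ari}{\mathrm{ari}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Sp}{\mathrm{Sp}}
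\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\WD}{\mathit{WD}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pair}[1]{\langle #1 \rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{des}[thm]{Desideratum}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{On generalized Whittaker models of representations in an $L$-packet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, in terms of root numbers, which members of a generic $L$-packet
of a $p$-adic classical group have a generalized Whittaker model
for a given nilpotent orbit, and with what multiplicity.
For a regular orbit, this is the existence and uniqueness of the generic member.
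We deduce the non-archimedean case of the wavefront set conjecture of Jiang, Liu and Zhang,
and a formula for the leading coefficients of the local character expansion.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of characteristic zero,
and let $G$ be a special orthogonal, unitary, symplectic or metaplectic group over $F$,
with Lie algebra $\g$.
A nilpotent element $f \in \g$ attaches to each smooth representation $\pi$ of $G$
a vector space $\Wh_f(\pi)$, its generalized Whittaker quotient.
A regular $f$ amounts to a Whittaker datum $\w$,
and then $\Wh_f(\pi) \neq 0$ means that $\pi$ is $\w$-generic.
For irreducible $\pi$, the wavefront set $\WF(\pi)$ is the closure of the union of
the nilpotent $G$-orbits $\OO$ whose coefficient $c_\OO(\pi)$
in the local character expansion is nonzero.
\par
\vskip 10pt

The local Langlands correspondence labels $\pi$ by an $L$-parameter $\phi$
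and a character $\eta = \iota(\pi)$ of a finite group $S_\phi$.
For quasi-split classical groups, Atobe \cite[Theorem 3.1]{At1} gave a short proof that
a $\w$-generic member of the $L$-packet $\Pi_\phi$ has $\eta = 1$, when $\iota$ is normalized by $\w$.
Conversely, this member is $\w$-generic if $\phi$ is generic,
that is, if $L(s,\phi,\Ad)$ is regular at $s=1$ (see \cite[Appendix B]{GI}).
Tempered parameters are generic.
An approach through character expansions is due to Konno \cite{Ko} and Varma \cite{Va2}.
\par

These results concern only the regular orbits.
One would like to read off from $(\phi,\eta)$ the models of all members of $\Pi_\phi$,
for all orbits.
Jiang, Liu and Zhang \cite{JLZ} used root numbers to define
a set $\WF_\ari(\phi,\eta)$ of nilpotent $G$-orbits (see \S \ref{sec.chain}),
and predicted the following.

\begin{conj}[{\cite[Conjecture 1.2]{JLZ}}]\label{conj}
If $\phi$ is generic, then the maximal orbits in $\WF(\pi)$
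are exactly the maximal elements of $\WF_\ari(\phi,\eta)$.
\end{conj}

The Bessel and Fourier--Jacobi models of $\pi$ are described by
the local Gan--Gross--Prasad conjecture \cite{GGP}, which is now a theorem.
Using it, Jiang--Zhang \cite{JZ} and Chen--Jiang--Liu--Zhang \cite{CJLZ}
determined the first descent of $\pi$,
that is, its deepest nonzero Bessel or Fourier--Jacobi quotient.
This controls the largest Jordan block occurring in $\WF(\pi)$.
However, by an example of Tsai \cite{Ts},
the maximal orbits of a single representation can have different Jordan types.
Waldspurger \cite{W2} computed the geometric wavefront sets of
the tempered unipotent representations of $\SO(2n+1)$.
For upper bounds on geometric wavefront sets, see \cite{HLLS} and \cite{AC}.
For a packet of supercuspidal representations, those bounds are the regular orbit,
so they do not distinguish its members.
\par
\vskip 10pt

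In this paper we extend Atobe's theorem from the regular orbits to all nilpotent orbits.
Call $f$ \emph{good} if the underlying space is an orthogonal sum of Jordan blocks of $f$.
This is automatic for unitary groups.
Removing the blocks one at a time, largest first, gives classical groups
$G = G_0, G_1, \dots, G_k$.
A \emph{chain} is a sequence of tempered parameters $\phi_i$ of the $G_i$, for $i \geq 1$,
subject to explicit conditions on the root numbers of neighbouring terms.
Let $\nu_f(\phi,\eta) \leq \infty$ be the number of chains for $(\phi,\eta)$;
it is defined in \S \ref{sec.chain} in terms of parameters alone.
Our main result, Theorem \ref{main}, says that for generic $\phi$ and good $f$,
\[
\dim \Wh_f(\pi) = \nu_f(\phi,\eta).
\]
It also says that the maximal orbits in $\WF(\pi)$ are
the good orbits with $0 < \nu_f(\phi,\eta) < \infty$,
that $c_\OO(\pi) = \nu_f(\phi,\eta)$ for these orbits,
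and that they determine $\dim \Wh_f(\pi)$ for every other $f$.
In particular Conjecture \ref{conj} is true.
The group need not be quasi-split, and the residual characteristic is arbitrary.
\par

The idea is the following.
The functor $\Wh_f$ is a composite of Bessel and Fourier--Jacobi functors $D$.
The Gan--Gross--Prasad conjecture describes the tempered irreducible quotients of $D(\pi)$,
and this gives $\dim \Wh_f(\pi) \geq \nu_f(\phi,\eta)$.
The difficulty is the opposite inequality.
In general $D(\pi)$ has infinite length and has non-tempered subquotients,
about which that conjecture is silent.
We show that generalized Whittaker quotients of tempered representations
carry a positive definite inner product, with tempered completion.
We also show that they are detected by characters of compact open subgroups
which do not depend on the representation.
The first fact embeds $D(\pi)$ into the product of its tempered irreducible quotients,
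and the second lets us apply the remaining functors to this product.
Both hold for all reductive groups.
The compact subgroups are a variant of those of Rodier \cite{Ro}
and M{\oe}glin--Waldspurger \cite{MW1}.
For regular $f$, the inner product is the stable integral of Lapid--Mao \cite{LM},
and a categorical analogue of the second fact is due to Raskin \cite{Ra}.
\par
\vskip 10pt

For non-generic $\phi$ we prove the formula only for the standard module.
For $\pi$ itself this gives $\dim \Wh_f(\pi) \leq \nu_f(\phi,\eta)$,
which for regular $f$ is Atobe's statement.
We do not give a new proof of the regular case:
it is part of the Gan--Gross--Prasad conjecture, which we use.
Nor do we treat $L$-packets of exceptional groups.
\par

For real classical groups, a large part of Conjecture \ref{conj} was recently proven by
Jiang--Liu--Luo--Ma--Zhang \cite{JLLMZ}.
For finite classical groups, see Wang \cite{Wa}.

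\subsection*{Notations}
We write $\oo$ for the ring of integers of $F$, $\varpi$ for a uniformizer,
and $q$ for the cardinality of the residue field.
We fix a character $\psi$ of $F$ which is trivial on $\oo$ but not on $\varpi^{-1}\oo$.
Dimensions and counts lie in $\Z_{\geq 0} \cup \{\infty\}$, with $0 \cdot \infty = 0$.
The $(N,\chi)$-coinvariants of $\pi$ are denoted by $\pi_{N,\chi}$.
A smooth representation, not necessarily admissible, is \emph{unitary}
if it is equipped with an invariant inner product.
It is \emph{tempered} if moreover its completion is weakly contained in the regular representation.
For irreducible representations this is the usual notion (see \cite{CHH}).

\section{Local Langlands correspondence and chains of parameters}
In this section we fix definitions and state the known results that we use.

\subsection{Generalized Whittaker quotients}\label{sec.Wh}
In this subsection, $G$ is the group of $F$-points of any connected reductive group,
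or a finite central extension of such a group.
Fix an invariant non-degenerate symmetric form $\kappa$ on $\g$.
The exponential map is defined and equivariant on an invariant neighbourhood of $0$ in $\g$.
(For an extension of degree $d$, define $\exp X$ as the $d$-th power of any lift of $\exp(X/d)$.)
It gives the canonical lifts of unipotent subgroups.
\par

Let $f \in \g$ be nilpotent.
Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $[h,f]=-2f$, taking $e=h=0$ if $f=0$.
Let $\g_i$ be the $i$-eigenspace of $\ad(h)$.
The form
\[
\omega(X,Y) = \kappa(f,[X,Y])
\]
pairs $\g_i$ only with $\g_{2-i}$, and its radical is the centralizer $\g^f \subset \g_{\leq 0}$.
On a unipotent subgroup whose Lie algebra is isotropic for $\omega$,
the formula $\psi_f(\exp X) = \psi(\kappa(f,X))$ defines a character.
Put $U = \exp \g_{\geq 1}$ and $U_2 = \exp \g_{\geq 2}$.
Let $\Omega$ be the irreducible smooth representation of $U$ on which $U_2$ acts by $\psi_f$.
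For a smooth representation $\pi$ of $G$, put
\[
\Wh_f(\pi) = (\pi \otimes \Omega^\vee)_U.
\]
This is an exact functor.
If $\lag \subset \g_1$ is Lagrangian and $N = \exp(\lag \oplus \g_{\geq 2})$,
the Stone--von Neumann theorem gives
\begin{equation}\label{SvN}
\pi_{U_2,\psi_f} \cong \Omega \otimes \Wh_f(\pi), \qquad
\pi_{N,\psi_f} \cong \Omega_{N,\psi_f} \otimes \Wh_f(\pi), \qquad
\dim \Omega_{N,\psi_f} = 1.
\end{equation}
Let $M \subset G$ be given by a connected reductive subgroup centralizing the triple,
and let $\widetilde{M}$ be the pullback to $M$ of the metaplectic cover of $\Sp(\g_1)$.
Then $\widetilde{M}$ acts on $\Omega$ by the Weil representation,
and hence acts smoothly on $\Wh_f(\pi)$.
\par

Now let $\pi$ be irreducible.
Near the identity its character is $\sum_\OO c_\OO(\pi) \widehat{\mu}_\OO$,
where $\mu_\OO$ is the invariant measure on the nilpotent orbit $\OO$, normalized as in \cite{MW1}.
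It is a Radon measure on $\g$, and $\mu_\OO(\varpi^{-2}S) = q^{\dim \OO}\mu_\OO(S)$.
Our sign convention is as follows.
Let $L$ be a lattice having a conjugate in a sufficiently small neighbourhood of $0$,
and let $L^*$ be its dual for $\kappa$.
If $\exp X \mapsto \psi(\kappa(f,X))$ is a character of a group $\exp L$,
then its multiplicity in $\pi$ is
\begin{equation}\label{LCE}
\sum_\OO c_\OO(\pi)\, \mu_\OO(f + L^*).
\end{equation}
Orbits are ordered by closure in the topology of $F$.

\begin{thm}[\cite{MW1}, \cite{Va1}, \cite{Pa}]\label{MW}
Let $\pi$ be irreducible.
If $\Wh_f(\pi) \neq 0$, then $f \in \WF(\pi)$.
If the orbit $\OO$ of $f$ is maximal in $\WF(\pi)$, then $c_\OO(\pi) = \dim \Wh_f(\pi)$;
in particular, this is a positive integer.
\end{thm}

\subsection{Classical groups and descent}\label{sec.desc}
Let $E$ be $F$ or a quadratic extension of $F$.
Let $V$ be a non-degenerate orthogonal or symplectic space if $E=F$,
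and a non-degenerate Hermitian space otherwise.
A \emph{classical group} is one of
$G = \SO(V)$, $\U(V)$, $\Sp(V)$, $\Mp(V)$.
Representations of $\Mp(V)$ are always genuine.
We write $\g = \g(V)$, and take for $\kappa$ the trace form of the $F$-vector space $V$.
\par

Suppose that $V = V_1 \perp W$,
and that $f_1 \in \g(V_1)$ is nilpotent with a single Jordan block.
In the four cases above, put $G' = \SO(W)$, $\U(W)$, $\Mp(W)$, $\Sp(W)$, respectively.
Then
\[
D(\pi) = \Wh_{f_1}(\pi)
\]
is a smooth representation of $G'$.
(For unitary groups, we twist by a fixed unitary character of $\widetilde{M}$
to descend the action to $\U(W)$.
This is the usual choice of splitting.)
For irreducible $\sigma$, the space $\Hom_{G'}(D(\pi),\sigma)$ is the space of
Bessel functionals on $\pi \otimes \sigma^\vee$ if $\dim V_1$ is odd,
and of Fourier--Jacobi functionals if $\dim V_1$ is even (see \cite[\S 12]{GGP}).
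If $\dim V_1 = 1$, then $D$ is restriction to $G'$.
\par

A nilpotent $f \in \g$ is \emph{good} if
\begin{equation}\label{good}
V = V_1 \perp \dots \perp V_k, \qquad f = f_1 + \dots + f_k, \qquad
\dim V_1 \geq \dots \geq \dim V_k > 0,
\end{equation}
where each $f_i \in \g(V_i)$ has a single Jordan block.
By the classification of nilpotent orbits, every $f$ is good in the Hermitian case.
In the orthogonal (resp.~symplectic) case,
$f$ is good if and only if all its blocks have odd (resp.~even) size.
If $f$ is not good, the centralizer of $(e,h,f)$ contains a group $\Sp(2j,F)$ with $j \geq 1$.
\par

Given \eqref{good}, put $W_i = V_{i+1} \perp \dots \perp V_k$.
Starting from $G_0 = G$, we obtain classical groups $G_i$ on $W_i$,
and functors $D_i = \Wh_{f_i}$ from representations of $G_{i-1}$ to those of $G_i$.

\subsection{Local Langlands correspondence}
Let $\Phi(G)$ be the set of $L$-parameters of $G$,
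regarded as (conjugate) self-dual representations of $\WD_E = W_E \times \SL_2(\C)$
as in \cite[\S\S 8, 11]{GGP}.
Let $\Phi_\temp(G)$ be the subset of tempered ones.
Let $S_\phi$ be the component group of the centralizer of $\phi$ in the dual group.
For $a \in S_\phi$, we write $\phi^a$ for the $(-1)$-eigenspace of an involution representing $a$.
\par

Put $\Pi(G) = \Irr(G)$, except that for $G = \SO(V)$ with $\dim V$ even
we identify representations which are conjugate under $\mathrm{O}(V)$.
In that case, put $\delta(\phi) = 2$ if $\phi \neq 0$ has
no irreducible orthogonal summand of odd dimension.
In all other cases put $\delta(\phi) = 1$.
Thus $\delta(\phi)$ is the number of classes of $L$-parameters,
up to conjugacy in the dual group, which give $\phi$.
For each group we fix a normalization as in \cite[\S\S 9--11]{GGP},
that is, a Whittaker datum on a quasi-split pure inner form, or an additive character for $\Mp(V)$.

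\begin{des}\label{des}
\begin{enumerate}
\item
There are a partition $\Pi(G) = \bigsqcup_{\phi \in \Phi(G)} \Pi_\phi$
and injections $\iota \colon \Pi_\phi \to \widehat{S_\phi}$.
Each class $[\pi] \in \Pi_\phi$ consists of $\delta(\phi)$ representations.
They are tempered if and only if $\phi$ is.
\item
Let $\pi^0$ be an irreducible tempered representation, with parameter $\phi^0$,
of a group in the Witt tower of $G$.
Let $\tau_1,\dots,\tau_l$ be unitary discrete series representations of general linear groups over $E$,
with parameters $\rho_1,\dots,\rho_l$.
For $s \in \C^l$, consider the normalized induction to $G$ and the parameter
\[
I_s = \Ind(\tau_1|\det|_E^{s_1} \otimes \dots \otimes \tau_l|\det|_E^{s_l} \otimes \pi^0),
\qquad
\phi(s) = \phi^0 \oplus \bigoplus_{j=1}^l
(\rho_j|\cdot|^{s_j} \oplus {}^c\rho_j^\vee|\cdot|^{-s_j}).
\]
If $s_1 \geq \dots \geq s_l > 0$, the Langlands quotient of $I_s$
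has parameter $\phi(s)$ and character $\iota(\pi^0)$.
If $s$ is purely imaginary and in general position,
then $I_s$ is irreducible, with parameter $\phi(s)$ and character $\iota(\pi^0)$.
In both cases $S_{\phi(s)} = S_{\phi^0}$.
\item
If $\phi$ is generic, the standard module $I(\pi)$ of each member $\pi$ of $\Pi_\phi$ is irreducible.
\end{enumerate}
\end{des}

\begin{rem}
For (1) and (2), see \cite{Ar}, \cite{Mok}, \cite{KMSW}, \cite{CZ}, \cite{Is} and \cite{GS}.
For (3), see \cite{MW2}, \cite{GI} and \cite{At2}.
As in \cite{At1}, we take the endoscopic classification as given.
The hypotheses on which it rests are discussed in \cite{AGIKMS}.
\end{rem}

\subsection{The Gan--Gross--Prasad conjecture}
Let $V = V_1 \perp W$, $G'$ and $D$ be as in \S \ref{sec.desc}.
For $\phi \in \Phi(G)$ and $\phi' \in \Phi(G')$,
the recipe of \cite[\S 17]{GGP} gives two characters
\[
\chi^+(\phi,\phi') \in \widehat{S_\phi}, \qquad \chi^-(\phi,\phi') \in \widehat{S_{\phi'}}.
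\]
It is stated there for $\pi \otimes \sigma^\vee$, and for normalizations adapted to $(V,W,f_1)$.
We rewrite it for $\sigma$ and for our fixed normalizations,
by the rules of \cite[\S\S 9--11]{GGP} (see also \cite{Ka}, \cite{GS}).
The values of $\chi^\pm$ are explicit products of root numbers and values of determinants.
For example, in the orthogonal case,
\begin{equation}\label{GP}
\chi^+(\phi,\phi')(a) = \ep(\tfrac12,\phi^a \otimes \phi',\psi)\,
\det(\phi^a)(-1)^{\frac12\dim \phi'} \det(\phi')(-1)^{\frac12\dim \phi^a},
\end{equation}
and $\chi^-$ is obtained by exchanging $\phi$ and $\phi'$.
In \eqref{GP}, the even orthogonal group has the normalization
attached to the discriminant $c$ of the odd-dimensional space.
Replacing $c$ by $c'$ multiplies $\iota$ by $a \mapsto \det(\phi^a)(c/c')$ (see \cite{AG}).

\begin{thm}[\cite{W1}, \cite{BP}, \cite{GI}, \cite{At2}, with {\cite[\S 19]{GGP}}]\label{GGP}
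Let $\phi$ and $\phi'$ be tempered, and let $[\pi] \in \Pi_\phi$.
Then
\[
\sum_{[\sigma] \in \Pi_{\phi'}} \dim \Hom_{G'}(D(\pi),\sigma) =
\begin{cases}
1 & \text{if } \iota(\pi) = \chi^+(\phi,\phi'), \\
0 & \text{otherwise}.
\end{cases}
\]
In the first case, the class which contributes has $\iota(\sigma) = \chi^-(\phi,\phi')$.
The terms do not depend on the representatives $\pi$ and $\sigma$.
\end{thm}

The usual statement sums over the relevant pure inner forms of $(V,W)$.
It gives the one above because, by Witt's theorem, $V$ and $V_1$ determine $W$.
\par

We need only one property of the recipe.
The root number of a sum $\rho \oplus {}^c\rho^\vee$ occurring in it is $\det(\rho)(-1)$ or $1$
(see \cite[\S 5]{GGP}).
Neither this number nor the determinant of the sum changes
when $\rho$ is twisted by an unramified character.
Hence:
\begin{itemize}
\item[($*$)]
If either argument of $\chi^\pm$ is $\phi(s)$,
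with $s$ of one of the two kinds in Desideratum \ref{des} (2),
then $\chi^+$ and $\chi^-$ do not depend on $s$.
\end{itemize}

\subsection{Chains}\label{sec.chain}
Let $f$ be good, and fix a decomposition \eqref{good}.
Write $\chi_i^\pm$ for the characters attached to $D_i$.
Let $\phi_0 = \phi \in \Phi(G)$ and $\eta \in \widehat{S_\phi}$.
A \emph{chain} of type $f$ for $(\phi,\eta)$ is a sequence $(\phi_1,\dots,\phi_k)$,
with $\phi_i \in \Phi_\temp(G_i)$, such that
\begin{equation}\label{chain}
\eta = \chi_1^+(\phi_0,\phi_1), \qquad
\chi_i^-(\phi_{i-1},\phi_i) = \chi_{i+1}^+(\phi_i,\phi_{i+1}) \quad (1 \leq i < k).
\end{equation}
Since $W_k=0$, there is only one choice for $\phi_k$.
We count chains up to conjugacy in the dual groups, that is, we put
\[
\nu_f(\phi,\eta) = \sum_{(\phi_1,\dots,\phi_k)} \delta(\phi_1) \cdots \delta(\phi_k).
\]
In the orthogonal case, by \eqref{GP}, the second condition in \eqref{chain} reads
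\[
\ep(\tfrac12,\phi_i^a \otimes (\phi_{i-1} \oplus \phi_{i+1}),\psi)
= \det(\phi_i^a)(d_i)\, \det(\phi_{i-1} \oplus \phi_{i+1})(-1)^{\frac12\dim \phi_i^a}
\qquad (a \in S_{\phi_i}),
\]
where $d_i$ is the Gram determinant of $V_i \perp V_{i+1}$.
\par

Suppose that $f$ is regular, and that $\iota$ is normalized by its Whittaker datum.
Then $W_1$ is zero or an orthogonal line, so there is only one candidate for a chain.
One gets $\nu_f(\phi,\eta) = 1$ if $\eta = 1$, and $\nu_f(\phi,\eta) = 0$ otherwise.
\par

In this language, the set $\WF_\ari(\phi,\eta)$ of \cite{JLZ} consists of the good orbits for which,
for some decomposition \eqref{good}, the equations \eqref{chain} have
a solution in \emph{generic} parameters $\phi_i$.
By ($*$), each non-tempered $\phi_i$ in a solution can be replaced by a tempered one.
So the condition is equivalent to $\nu_f(\phi,\eta) > 0$.

\section{The multiplicity formula and the proof of Conjecture \ref{conj}}
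We can now state the main theorem.
It concerns the correspondence for which Desideratum \ref{des} and Theorem \ref{GGP} hold.

\begin{thm}\label{main}
Let $G$ be a classical group, $\phi \in \Phi(G)$, $[\pi] \in \Pi_\phi$ and $\eta = \iota(\pi)$.
Let $f \in \g$ be nilpotent, with orbit $\OO$.
\begin{enumerate}
\item
If $f$ is good, then for every decomposition \eqref{good},
\[
\dim \Wh_f(I(\pi)) = \nu_f(\phi,\eta).
\]
Hence $\dim \Wh_f(\pi) \leq \nu_f(\phi,\eta)$, with equality if $\phi$ is generic.
\item
Let $\phi$ be generic.
Then $\OO$ is a maximal orbit in $\WF(\pi)$ if and only if
$f$ is good and $0 < \nu_f(\phi,\eta) < \infty$.
In this case $c_\OO(\pi) = \nu_f(\phi,\eta)$.
\item
Let $\phi$ be generic, and suppose that $\OO$ is not one of the orbits in (2).
Then $\dim \Wh_f(\pi) = \infty$ if $\OO$ lies in the closure of one of them,
and $\Wh_f(\pi) = 0$ otherwise.
\end{enumerate}
In particular, Conjecture \ref{conj} holds.
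\end{thm}

In \S\S \ref{sec.compact}--\ref{sec.nonmax}, the group $G$ is any group as in \S \ref{sec.Wh},
and the local Langlands correspondence is not used.

\subsection{Compact open subgroups}\label{sec.compact}
Write $\g_1 = \lag \oplus \lag'$, where either both summands are Lagrangian, or $\lag = 0$.
Put
\[
\n = \lag \oplus \g_{\geq 2}, \qquad \q = \lag' \oplus \g_{\leq 0}, \qquad N = \exp \n.
\]
Then $\g = \n \oplus \q$, $\omega(\n,\n) = 0$ and $\kappa(f,\q) = 0$.
No nonzero element of $\n$ is orthogonal to $\q$ for $\omega$.
We consider lattices $L = A \oplus B$, where
\[
B = \bigoplus_{i \leq 1} B^i \text{ is a graded lattice in } \q, \qquad
A = \{X \in \n \mid \omega(X,B) \subset \oo\} = \bigoplus_{i \geq 1} A^i.
\]
Fix a lattice $\g_\circ$ on which $\exp$ is an open embedding obeying the Campbell--Hausdorff formula.
Let $t$ be the value at $\varpi$ of the cocharacter given by $h$,
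so that $\Ad(t) = \varpi^i$ on $\g_i$.
We say that $L$ has \emph{level} $m \in \Z$ if
\[
[L,L] \subset \varpi^m L, \qquad \omega(B,B) \subset \varpi^m \oo, \qquad
\Ad(t^j)L \subset \varpi^m \g_\circ \text{ for some } j.
\]
Every $L$ has some level.
For $r \geq 0$, define $L_r = A_r \oplus B_r$ by
\[
A_r = \varpi^{-r}A^1 \oplus \bigoplus_{i \geq 2} \varpi^{4r(1-i)}A^i, \qquad
B_r = \varpi^{r}B^1 \oplus \bigoplus_{i \leq 0} \varpi^{4r(1-i)}B^i.
\]
This is a lattice of the same kind.
The $A_r$ increase to $\n$, and the $B_r$ decrease to $0$.
Since
$\varpi^{5r}L \subset \Ad(t^{4r})L_r \subset \varpi^{3r}L$,
the lattice $L_r$ has level $m+r$ if $L$ has level $m$.

\begin{lem}\label{group}
For each $d \geq 0$ there is $m_d$ such that the following hold for every $L$ of level $m_d$.
\begin{enumerate}
\item
$K_L = \exp L$ is a compact open subgroup, and $K_L = \exp(A)\exp(B)$.
\item
The formula
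$\lambda(\exp(a+b)) = \psi(\kappa(f,a) - \frac12\omega(a,b))$, for $a \in A$ and $b \in B$,
defines a character of $K_L$.
\item
If $Y \in \varpi^{-d}L$, then $y = \exp Y$ normalizes $K_L$, and for $X \in L$,
\[
\lambda(y \exp(X) y^{-1}) = \lambda(\exp X)\, \psi(\omega(Y,X)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The valuations of the coefficients of the exponential and Campbell--Hausdorff series
are bounded below by a linear function of the degree.
So if the level is large, then for $X,X' \in L$ we have $\exp X \exp X' = \exp X''$ with
\[
X'' = X + X' + \tfrac12[X,X'] + Z \equiv X+X' \bmod 2\varpi L,
\]
where $Z$ lies in the $\oo$-span of $[L,L]$.
Thus $K_L$ is a group, and successive approximation gives $K_L = \exp(A)\exp(B)$.
\par

Since $\omega(L,L) \subset \oo$, we have $\kappa(f,Z) \in \oo$.
The class of $\frac12\omega(a,b)$ in $F/\oo$ depends only on $a+b$ modulo $2L$.
For $X = a+b$ and $X' = a'+b'$, we have
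\[
\tfrac12\omega(X,X') - \tfrac12\omega(a+a',b+b') + \tfrac12\omega(a,b) + \tfrac12\omega(a',b')
= \omega(b,a') + \tfrac12\omega(b,b') \in \oo.
\]
This proves (2).
Finally, $\Ad(y)X = X + [Y,X+Z']$ with $Z' = \sum_{j \geq 1} \ad(Y)^jX/(j+1)!$.
If the level is large, then $Z' \in \varpi^d L$ and $[Y,X+Z'] \in 2L$.
This proves (3).
\end{proof}

Fix $d$ such that $\frac12 \in \varpi^{-d}\oo$ and $A_1 \subset \varpi^{-d}A$ for all $L$.
Call $L$ \emph{admissible} if it has level $m_d$.
Admissible lattices exist, and if $L$ is admissible, so are all the $L_r$.
Let $P_L$ be the idempotent attached to $(K_L,\lambda)$.
Put $P_r = P_{L_r}$ and $N_r = \exp A_r$.
For a compact open subgroup $N' \subset N$, let $Q_{N'}$ be the idempotent attached to $(N',\psi_f)$.
Note that $\lambda = \psi_f$ on $N_r$ and $\lambda = 1$ on $\exp B_r$.
By Lemma \ref{group} (1),
\begin{equation}\label{PQ}
P_r v = Q_{N_r} v \quad \text{for every vector $v$ fixed by $\exp B_r$}.
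\end{equation}

\begin{prop}\label{howe}
Let $L$ be admissible.
\begin{enumerate}
\item
For each $j \geq 1$ there is $r_j$, with $r_1 = 0$, such that
for $r \geq r_j$ and every group $N_r \subset N' \subset N_{r+j}$,
\[
P_r Q_{N'} P_r = [N':N_r]^{-1} P_r.
\]
\item
For every smooth representation $\pi$, the maps $P_r\pi \to \pi_{N,\psi_f}$, $r \geq 0$, are injective.
Their images increase and exhaust $\pi_{N,\psi_f}$.
In particular, if $\lag$ is Lagrangian,
\begin{equation}\label{sup}
\dim \Wh_f(\pi) = \sup_{r \geq 0} \dim P_r\pi.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We have $A_{r+j} \subset \varpi^{-jd}A_r$.
Choose $r_j$ so that $L_{r_j}$ has level $m_{jd}$.
Let $y = \exp Y \in N_{r+j} \setminus N_r$.
Since $Y \notin A_r$, there is $b \in B_r$ with $\psi(\omega(Y,b)) \neq 1$.
By Lemma \ref{group} (3),
\[
P_r\, y\, P_r = P_r\, y \exp(b)\, P_r = \psi(\omega(Y,b))\, P_r\, y\, P_r.
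\]
So $P_r\, y\, P_r = 0$, and (1) follows.
\par

Let $v \in P_r\pi$ be nonzero, and put $v_s = Q_{N_s}v$ for $s \geq r$.
By \eqref{PQ} we have $v_s \in P_s\pi$, and by (1) we have
$P_s v_{s+1} = [N_{s+1}:N_s]^{-1}v_s$.
Hence all $v_s$ are nonzero.
As $N = \bigcup_s N_s$, the image of $v$ in $\pi_{N,\psi_f}$ is nonzero.
Any vector $v \in \pi$ is fixed by $\exp B_s$ for large $s$,
and then $v$ and $P_s v$ have the same image, by \eqref{PQ}.
This gives the remaining assertions.
\end{proof}

M{\oe}glin and Waldspurger prove a statement like (2) for an irreducible $\pi$,
a maximal orbit, and $r$ large in terms of $\pi$.
We need it without these restrictions.

\subsection{A canonical inner product}
Let $M$ and $\widetilde{M}$ be as in \S \ref{sec.Wh}.

\begin{prop}\label{unitary}
If $\pi$ is a unitary (resp.~tempered) smooth representation of $G$,
then $\Wh_f(\pi)$ is a unitary (resp.~tempered) representation of $\widetilde{M}$.
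\end{prop}
\begin{proof}
We use \S \ref{sec.compact} with $\lag = 0$, so that $N = U_2$.
Let $v,w \in \pi$ be fixed by $\exp B_r$, where $r \geq r_j$.
For $N_r \subset N' \subset N_{r+j}$, Proposition \ref{howe} (1) and \eqref{PQ} give
\begin{equation}\label{stable}
\int_{N'} \pair{uv,w}\psi_f(u)^{-1}du
= \vol(N')\pair{P_rQ_{N'}P_r v, P_r w}
= \vol(N_r)\pair{P_r v,P_r w}.
\end{equation}
Taking $j=1$, we see that the integral over $N_r$ has the same value
for all $r$ such that $\exp B_r$ fixes $v$ and $w$.
Call this value $(v,w)$.
We have $(v,v) \geq 0$, with equality if and only if $Q_{N_r}v = 0$ for large $r$.
So $(\cdot,\cdot)$ is an inner product on $\pi_{U_2,\psi_f}$.
\par

Let $g \in MU$.
It normalizes $U_2$ and fixes $\psi_f$.
It also preserves $du$, since each $\g_i \cong \g_{-i}$ is a self-dual $M$-module.
As $\Ad(g)$ preserves the filtration $\g_{\geq i}$, there is $j \geq 1$ such that
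$N_{r} \subset g^{-1}N_{r+j}\,g \subset N_{r+2j}$ for all $r$.
Hence $(gv,gw) = (v,w)$ by \eqref{stable}.
By \eqref{SvN} and Schur's lemma, $(\cdot,\cdot)$ is the tensor product of
the inner product of $\Omega$ and an $\widetilde{M}$-invariant inner product on $\Wh_f(\pi)$.
\par

Let $\xi \in \Wh_f(\pi)$ be the class of $v \otimes \alpha \in \pi \otimes \Omega^\vee$.
The orthogonality relations for $\Omega$ give, for a suitable Haar measure,
\begin{equation}\label{coeff}
\pair{x\xi,\xi} = \int_{U/U_2} (uxv,v)\,\pair{ux\alpha,\alpha}\,du
\qquad (x \in \widetilde{M}).
\end{equation}
Let $K$ be a compact open subgroup fixing $v$, and let $x$ run over a compact set.
The matrix coefficients of $\Omega^\vee$ have compact support modulo $U_2$,
so $u$ may be taken in a fixed compact subset of $U$.
All the vectors $uxv$ are then fixed by one group $\exp B_r$,
with $r$ depending on $v$ only through $K$.
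So \eqref{coeff} integrates the function $\pair{gv,v}$ against measures
of bounded mass, supported in a fixed compact subset of $G$.
The same measures serve for every $K$-fixed vector in every unitary representation.
\par

Now let $\pi$ be tempered.
Then $\pair{gv,v}$ is a locally uniform limit of functions $\pair{gv_n,v_n}$,
where $v_n$ lies in a finite direct sum of copies of $C_c^\infty(G)$.
Averaging over $K$, we may assume that $K$ fixes $v_n$.
Let $\xi_n$ be the class of $v_n \otimes \alpha$.
By the preceding paragraph, $\pair{x\xi_n,\xi_n} \to \pair{x\xi,\xi}$ locally uniformly.
The functions $\pair{x\xi_n,\xi_n}$ are positive definite.
They have compact support by \eqref{coeff}, because $M \ltimes U$ is closed in $G$.
So they are matrix coefficients of the regular representation of $\widetilde{M}$.
Since the vectors $\xi$ span $\Wh_f(\pi)$, it is tempered.
\end{proof}

\begin{prop}\label{sum}
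Let $\Sigma$ be a tempered smooth representation of $G$ of at most countable dimension.
Then
\[
\dim \Wh_f(\Sigma) = \sum_{\sigma} \dim \Hom_G(\Sigma,\sigma) \cdot \dim \Wh_f(\sigma),
\]
where $\sigma$ runs over the classes of irreducible tempered representations of $G$.
\end{prop}
\begin{proof}
Take finitely many $\sigma$, and for each of them $n_\sigma$ linearly independent maps $\Sigma \to \sigma$.
By Schur's lemma, $\Sigma \to \bigoplus \sigma^{n_\sigma}$ is surjective.
Since $\Wh_f$ is exact, the left-hand side is at least the right-hand side.
\par

For the converse, write the completion of $\Sigma$ as a direct integral
of irreducible unitary representations $\mathcal{H}_z$.
Almost all of them are tempered.
Choose a countable basis $(v_i)$ of $\Sigma$, sections $v_i(z)$ representing it,
and compact open subgroups $K_i$ fixing $v_i$.
For almost all $z$, the group $K_i$ fixes $v_i(z)$.
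As $G/K_i$ is countable, the linear map $v_i \mapsto v_i(z)$ is $G$-equivariant for almost all $z$.
It takes values in the smooth part of $\mathcal{H}_z$, which is irreducible.
So the maps $\Sigma \to \sigma$ separate the vectors of $\Sigma$.
Restricting them to $P_r\Sigma$, with $\lag$ Lagrangian, we get
\[
\dim P_r\Sigma \leq \sum_\sigma \dim \Hom_G(\Sigma,\sigma) \cdot \dim P_r\sigma.
\]
Now apply \eqref{sup} to $\Sigma$ and to each $\sigma$.
\end{proof}

\subsection{Non-maximal orbits}\label{sec.nonmax}
The next result is a converse to Theorem \ref{MW}.
For $\GL_n$, the non-vanishing was shown by Gomez--Gourevitch--Sahi \cite{GGS}.

\begin{prop}\label{nonmax}
Let $\pi$ be irreducible.
If the orbit $\OO$ of $f$ lies in $\WF(\pi)$ and is not maximal there,
then $\dim \Wh_f(\pi) = \infty$.
\end{prop}
\begin{proof}
Take $\lag$ and $\lag'$ Lagrangian, so that $\omega(\q,\q) = 0$.
For an admissible $L = A \oplus B$, put $L' = 2A \oplus B$.
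Then $\exp L'$ is normal in $K_L$, with quotient $A/2A$,
and $\lambda(\exp X) = \psi(\kappa(f,X))$ for $X \in L'$.
By Lemma \ref{group} (3), all extensions of this character to $K_L$
are conjugate to $\lambda$ by elements of $\exp(\frac12 B)$.
So its multiplicity in $\pi$ is $[A:2A]\dim P_L\pi$.
If $L$ has a sufficiently small conjugate, then \eqref{LCE} and \eqref{sup} give
\begin{equation}\label{lower}
[\oo:2\oo]^{\dim \n} \dim \Wh_f(\pi) \geq \sum_{\OO'} c_{\OO'}(\pi)\,\mu_{\OO'}(f+L'^*).
\end{equation}
\par

We now choose $L$.
The decompositions $\g = [e,\g] \oplus \g^f$ and $\g = [f,\g] \oplus \g^e$ are dual for $\kappa$,
and $\n \subset [e,\g]$.
Fix graded lattices $B' \subset \q \cap [e,\g]$ and $C \subset \g^f$,
and let $A' \subset \n$ be dual to $B'$ for $\omega$.
For integers $n \geq c$, put
\[
L = \Ad(t^{-n})(\varpi^n A' \oplus \varpi^n B' \oplus \varpi^{2n-c}C).
\]
This is a lattice as in \S \ref{sec.compact}.
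It has level $c-c_0$, with $c_0$ independent of $n$ and $c$.
So it is admissible if $c$ is large.
Let $R \subset [f,\g]$ and $\Lambda \subset \g^e$ be the $\kappa$-duals of $2A' \oplus B'$ and $C$.
Then
\[
\Ad(t^n)(f+L'^*) = \varpi^{-2n}S_n, \qquad
\text{where } S_n = f + \varpi^n R + \varpi^c\Lambda.
\]
Let $R' \subset [e,\g]$ be the lattice with $[R',f] = R$.
For large $c$, the map $(X,Y) \mapsto \Ad(\exp X)(f+Y)$ is a bijection
from $\varpi^c R' \times \varpi^c\Lambda$ onto $S_c$,
isometric for the norms given by $R' \times \Lambda$ and $R \oplus \Lambda$.
It sends $(0,Y)$ to $f+Y$, and hence sends $\varpi^n R' \times \varpi^c\Lambda$ onto $S_n$.
In these coordinates, an invariant distribution is independent of $X$.
Since $\dim [e,\g] = \dim \OO$, we get
$\mu_{\OO'}(S_n) = q^{(c-n)\dim \OO}\mu_{\OO'}(S_c)$.
Therefore the right-hand side of \eqref{lower} equals
\[
q^{c\dim \OO}\sum_{\OO'} c_{\OO'}(\pi)\,\mu_{\OO'}(S_c)\,q^{n(\dim \OO' - \dim \OO)}.
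\]
Fix $c$ so large that, in addition, $S_c$ meets only the orbits whose closures contain $f$.
For these orbits $\mu_{\OO'}(S_c) > 0$.
Among those with $c_{\OO'}(\pi) \neq 0$, the ones of largest dimension are maximal in $\WF(\pi)$.
Their coefficients are positive by Theorem \ref{MW},
and their dimension exceeds $\dim \OO$ by hypothesis.
So the sum tends to $\infty$ with $n$.
\end{proof}

\subsection{Whittaker quotients in stages}
From now on $G$ is a classical group.
The next proposition is proven by exchanging roots.
Statements of this kind go back to Ginzburg--Rallis--Soudry \cite{GRS},
and the idea of deforming the grading is taken from \cite{GGS}.
We give the proof since we need an isomorphism, and not only simultaneous non-vanishing.

\begin{prop}\label{stages}
Let $f$ be good, with a decomposition \eqref{good}, and put $f' = f - f_1 \in \g(W_1)$.
For every smooth representation $\pi$ of $G$, we have
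$\Wh_f(\pi) \cong \Wh_{f'}(D_1(\pi))$.
\end{prop}
\begin{proof}
Choose triples $(e_1,h_1,f_1)$ in $\g(V_1)$ and $(e',h',f')$ in $\m = \g(W_1)$,
and use their sum as $(e,h,f)$.
Let
\[
\p = \m^\perp \cong \g(V_1) \oplus \Hom_E(W_1,V_1).
\]
Write $\m_b$ for the eigenspaces of $\ad(h')$ on $\m$,
and $\p_{a,b}$ for the joint eigenspaces of $\ad(h_1)$ and $\ad(h')$ on $\p$.
We have $\omega = \omega_1 + \omega'$, with the summands defined by $f_1$ and $f'$.
The spaces $\m$ and $\p$ are orthogonal for both forms, and $\omega_1$ vanishes on $\m$.
On $\p$, the form $\omega_1$ pairs $\p_{a,b}$ only with $\p_{2-a,-b}$,
and $\omega'$ pairs $\p_{a,b}$ only with $\p_{-a,2-b}$.
\par

Suppose that a nonzero vector of $\p_{a,b}$ commutes with $f_1$.
In $\g(V_1)$ this forces $a \leq 0$ and $b = 0$.
In $\Hom_E(W_1,V_1)$ it forces $a = 1-\dim V_1$ and $b \leq \dim V_2 - 1$.
Since $\dim V_1 \geq \dim V_2$, in both cases $a+sb \leq 0$ for all real $s$ with $0 < s \leq 1$.
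Hence, for such $s$, the form $\omega_1$ is non-degenerate on
\[
\vv_s = \bigoplus_{a+sb=1}\p_{a,b}.
\]
Put
\[
\rr_s = \m_{\geq 2} \oplus \bigoplus_{a+sb>1}\p_{a,b}, \qquad
\uu_s = \rr_s \oplus \m_1 \oplus \vv_s.
\]
Comparing weights, we see that $\uu_s$ consists of nilpotent elements,
that $[\uu_s,\uu_s] \subset \rr_s$, and that $\omega(\uu_s,\rr_s) = 0$.
The form $\omega$ is non-degenerate on $\m_1 \oplus \vv_s$.
Indeed, for $s<1$ it agrees with $\omega_1$ on $\vv_s$, and for $s=1$ this space is $\g_1$.
\par

Fix Lagrangians $\lag_\m \subset \m_1$ and $\lag_\p \subset \p_{1,0}$, and put
\[
\n_s^{\pm} = \rr_s \oplus \lag_\m \oplus \lag_\p \oplus \bigoplus_{a+sb=1,\ \pm b>0}\p_{a,b}.
\]
For $s<1$, both $\n_s^\pm/\rr_s$ are Lagrangian in $\uu_s/\rr_s$.
By the Stone--von Neumann theorem, the $\psi_f$-coinvariants of $\pi$
for $\exp \n_s^+$ and $\exp \n_s^-$ are isomorphic.
There are only finitely many $s$ with $\vv_s \neq \p_{1,0}$,
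and $\n_s^+ = \n_{s'}^-$ if $s<s'$ and none of them lies strictly between $s$ and $s'$.
Finally, $\n_1^-$ is the sum of $\g_{\geq 2}$ and a Lagrangian of $\g_1$.
By \eqref{SvN}, all these spaces of coinvariants are isomorphic to $\Wh_f(\pi)$.
\par

For small $s$, we have $\exp \n_s^\pm = N^{(2)} \ltimes N^{(1)}$, where
\[
N^{(1)} = \exp\Big(\lag_1 \oplus \bigoplus_{a \geq 2}\p_{a,b}\Big), \qquad
\lag_1 = \lag_\p \oplus \bigoplus_{b>0}\p_{1,b}, \qquad
N^{(2)} = \exp(\lag_\m \oplus \m_{\geq 2}).
\]
These are groups as in \eqref{SvN} for $f_1 \in \g$ and for $f' \in \m$,
and $\psi_f$ restricts to $\psi_{f_1}$ and $\psi_{f'}$ on them.
By \eqref{SvN}, the space $\pi_{N^{(1)},\psi_{f_1}}$ is the tensor product of $D_1(\pi)$ and a line.
The stabilizer of $\lag_1$ in $\widetilde{M}$ acts on this line by a smooth character.
This stabilizer contains $N^{(2)}$ and the preimage of the torus given by $h'$,
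which contracts $N^{(2)}$.
So the character is trivial on $N^{(2)}$.
Taking $(N^{(2)},\psi_{f'})$-coinvariants, we obtain $\Wh_{f'}(D_1(\pi))$.
\end{proof}

\subsection{Proof}
We prove Theorem \ref{main}, beginning with (1) for tempered $\phi$.
We use induction on $k$.
If $k=0$, both sides are $1$.
Let $k \geq 1$ and $f' = f-f_1$.
By Proposition \ref{unitary}, $D_1(\pi)$ is a tempered representation of $G_1$,
and its dimension is at most countable.
By Propositions \ref{stages} and \ref{sum},
\[
\dim \Wh_f(\pi) = \sum_\sigma \dim \Hom_{G_1}(D_1(\pi),\sigma) \cdot \dim \Wh_{f'}(\sigma),
\]
where $\sigma$ runs over the irreducible tempered representations of $G_1$.
Group the terms by the parameter $\phi_1$ of $\sigma$.
By Theorem \ref{GGP}, $\phi_1$ contributes only if $\eta = \chi_1^+(\phi,\phi_1)$.
In that case exactly $\delta(\phi_1)$ representations $\sigma$ are quotients of $D_1(\pi)$.
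Each occurs once, and has $\iota(\sigma) = \chi_1^-(\phi,\phi_1)$.
By the induction hypothesis,
\[
\dim \Wh_f(\pi) = \sum_{\phi_1 \colon \chi_1^+(\phi,\phi_1) = \eta}
\delta(\phi_1)\,\nu_{f'}(\phi_1,\chi_1^-(\phi,\phi_1)) = \nu_f(\phi,\eta).
\]
\par

Now let $\phi$ be arbitrary, and write $I(\pi) = I_s$ as in Desideratum \ref{des} (2).
Choose a purely imaginary $s'$ in general position,
so that $I_{s'}$ is irreducible and tempered, with data $(\phi(s'),\eta)$.
Unramified characters are trivial on compact subgroups.
So $I_s$ and $I_{s'}$ have isomorphic restrictions to every compact open subgroup.
By \eqref{sup},
\begin{equation}\label{deform}
\dim \Wh_f(I(\pi)) = \dim \Wh_f(I_{s'}) \quad \text{for every nilpotent } f.
\end{equation}
For good $f$, the right-hand side is $\nu_f(\phi(s'),\eta)$,
which equals $\nu_f(\phi,\eta)$ by ($*$).
The rest of (1) follows from the exactness of $\Wh_f$ and Desideratum \ref{des} (3).
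\par

Let $\phi$ be generic.
We claim that if $\OO$ is maximal in $\WF(\pi)$, then $f$ is good.
(For tempered representations of linear classical groups, this is due to M{\oe}glin \cite{Moe}.)
Otherwise we may take $M = \Sp(2j,F)$, or its preimage in $\Mp(V)$, in Proposition \ref{unitary}.
By Theorem \ref{MW} and \eqref{deform}, $\Wh_f(I_{s'})$ is then
a nonzero finite-dimensional tempered representation of $\widetilde{M}$.
Its tensor product with its dual is tempered and contains the trivial representation.
This is impossible, since $\widetilde{M}$ is not amenable.
\par

By Theorem \ref{MW} and Proposition \ref{nonmax}, the dimension of $\Wh_f(\pi)$ is
zero if $f \notin \WF(\pi)$,
the positive integer $c_\OO(\pi)$ if $\OO$ is maximal in $\WF(\pi)$,
and infinite otherwise.
Together with (1) and the claim, this proves (2) and (3).
\par

Finally, by (1) and \S \ref{sec.chain}, the set $\WF_\ari(\phi,\eta)$
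consists exactly of the good orbits contained in $\WF(\pi)$.
By the claim, it contains all maximal orbits in $\WF(\pi)$.
So the two sets have the same maximal elements.
The same argument applies if orbits are compared
by the closures of the corresponding geometric orbits.
This proves Conjecture \ref{conj}, and Theorem \ref{main}.
\qed

\subsection{Remark}
Let $\phi$ be tempered.
By the first equation in \eqref{chain}, a sequence $(\phi_1,\dots,\phi_k)$
is a chain for at most one member of $\Pi_\phi$.
This is the form which the uniqueness of the generic member takes for a general orbit.
Moreover, the proof shows that if $\nu_f(\phi,\eta)$ is finite,
then $\Wh_f(\pi)$ is a direct sum of lines, as with a Gelfand--Tsetlin basis.
The lines are indexed by the sequences $\pi = \sigma_0, \sigma_1, \dots, \sigma_k$
of irreducible tempered representations in which $\sigma_i$ is a quotient of $D_i(\sigma_{i-1})$.
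\par

The theorem also has a consequence for root numbers alone.
When $f$ has several blocks of the same size,
different decompositions \eqref{good} give different groups $G_i$,
and different systems of equations \eqref{chain}.
Theorem \ref{main} (1) shows that, for $\eta \in \iota(\Pi_\phi)$,
they all give the same number $\nu_f(\phi,\eta)$.

\end{document}
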